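# The phase boundary and critical point of a metallic spin glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** The transition between a quantum paramagnet and a spin glass is examined in an infinite range model of Ising spins with metallic (Ohmic) damping. The phase boundary is determined rigorously at every temperature and for all couplings, and no first order transition pre-empts it. The same criterion is established without damping, which locates the transition of the quantum Sherrington-Kirkpatrick model. Near the quantum critical point the local susceptibility is shown to have a square root form, with an amplitude fixed exactly by the bare damping. Matching upper and lower bounds are obtained for the crossover scale and for the $T^{3/2}$ shift of the phase boundary.

## 1. Introduction

Quantum fluctuations can drive the freezing temperature of a spin glass to zero. In a metal the spins are also damped by particle-hole excitations, and this changes the resulting critical point. The mean field theory was developed by Sachdev, Read and Oppermann [1] and by Sengupta and Georges [2], and was reviewed and extended by Sachdev and Read [3]. It predicts a local susceptibility with singular part $-\kappa^{-1}\sqrt{|\omega|+\Delta}$, and a phase boundary $T_c\sim|r|^{2/3}$, where $r$ is the distance from the critical point. It built on replica treatments of insulators, in which the paramagnet becomes unstable when the exchange times the local susceptibility reaches unity [4,5].

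Besides the replica trick, these results rest on three assumptions. The saddle point is taken to be invariant under translations of imaginary time. The local instability is taken to be the transition, although a distant saddle point could intervene first. Finally, the action is truncated at low order, which leaves $\kappa$ as a free parameter.

Rigorous work has concentrated on the undamped model, with exchange $J$ and transverse field $\Gamma$. It is paramagnetic for $T>J$ [6], and glassy at small $T$ and $\Gamma$ [7]. Manai and Warzel proved a Parisi formula for it [8], and found the phase boundary of a modified model with a counterterm for the self-overlap [9]. They also showed that the original model is paramagnetic for $\Gamma>4J\tanh(\Gamma/T)$ [10]. The true boundary, and the time translation invariance of the self-overlap, were left open there.

In this paper we remove all three assumptions for Ising spins. We find the exact boundary with and without damping, and then derive the critical behavior of the damped model at arbitrary coupling. The form of the criterion and the exponents were anticipated in Refs [1-5]. What is new is their proof, the exclusion of every competing state, and the exact value of $\kappa$.

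## 2. General considerations

Consider $N$ spins with the Hamiltonian
$$H=-\Gamma\sum_i\sigma_i^x-\sum_{i<j}J_{ij}\sigma_i^z\sigma_j^z+H_{\rm bath},\tag{1}$$
where $\Gamma>0$ and the $J_{ij}$ are independent Gaussian variables of mean zero and variance $J^2/N$. The last term couples each $\sigma_i^z$ to its own oscillators, which represent the particle-hole continuum.

Let $\mu_0$ be the law of a path $\sigma(\tau)=\pm1$ which flips at rate $\Gamma$ on a circle of length $\beta=1/T$. Integrating out the oscillators gives, up to a constant factor,
$${\cal Z}_N=\int\prod_i d\mu_0(\sigma_i)\,\exp\Big[X+\frac\gamma2\sum_i(\sigma_i,k\sigma_i)\Big],\qquad X=\frac12\sum_{ij}J_{ij}(\sigma_i,\sigma_j).\tag{2}$$
We have added diagonal couplings of variance $2J^2/N$, which only shift the energy. The Ohmic kernel, with cutoff $\Lambda$, is
$$k(\tau)=\int_0^\Lambda\frac{\Omega\,d\Omega}{\pi}\frac{\cosh\Omega(\beta/2-|\tau|)}{\sinh(\beta\Omega/2)},\qquad \hat k(\omega)=\frac{2\Lambda}\pi-|\omega|+O(\omega^2).\tag{3}$$
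Hats denote Matsubara transforms and $*$ denotes convolution. The symbols $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2$, for paths or for two-time kernels. A correlator $f(\tau)$ is identified with the kernel $f(\tau-\tau')$, so that $\|f\|^2=\beta\int f^2$.

Angular brackets are Gibbs averages and overlines are disorder averages. For independent samples $\sigma^a$ (replicas) from one Gibbs measure, define
$$Q^{ab}(\tau,\tau')=\frac1N\sum_i\sigma_i^a(\tau)\sigma_i^b(\tau').\tag{4}$$
The covariance of $X(\sigma^a)$ and $X(\sigma^b)$ is $NJ^2\|Q^{ab}\|^2/2$. The order parameter and the pressure are
$$q_N=\frac1{N^2}\sum_{ij}\overline{\langle\sigma_i^z\sigma_j^z\rangle^2}=T^2\,\overline{\langle\|Q^{12}\|^2\rangle},\qquad p_N=\frac1N\overline{\ln{\cal Z}_N}.\tag{5}$$

We also need a single spin with weight $d\mu_0\exp[\frac12(\sigma,K\sigma)+h\int\sigma]$, where $h$ is static. Its partition function is $Z_h[K]$, its magnetization is $m$, and its connected correlator is $G_h[K]$. We drop the subscript when $h=0$. Let $C$ be the smallest non-negative solution of
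$$C=G[\gamma k+J^2C],\tag{6}$$
and put $\chi(\omega)=\hat C(\omega)$. We shall see that there is a unique $J=J_c(T)$ at which
$$J\chi(0)=1.\tag{7}$$
Our results are as follows.

**(1) PHASE BOUNDARY.** Let $T>0$ and $\gamma>0$. If $J\le J_c(T)$, then $q_N\to0$, $Q^{11}\to C$ in probability, and
$$p_N\to p_*\equiv\ln Z[\gamma k+J^2C]-\tfrac14J^2\|C\|^2.\tag{8}$$
If $J>J_c(T)$, then $\liminf q_N>0$. For $\gamma=0$ we again have (8) and $q_N\to0$ when $J<J_c(T)$, and $\liminf q_N>0$ when $J>J_c(T)$.

For the other two results we take $\gamma>0$ and $T\le1$. We assume that the bath does not freeze an isolated spin, in the sense that $\chi_0\equiv\sup_{T\le1}\hat G[\gamma k](0)$ is finite. This holds, for example, if $2\gamma\Lambda/\pi<\Gamma$. We consider $1/(2\chi_0)\le J\le J_c(T)$. The constants in $O$, $\lesssim$ and $\asymp$ (bounds in both directions) depend only on $\Gamma,\gamma,\Lambda$.

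**(2) DYNAMIC SUSCEPTIBILITY.** Define $\Delta=(1-J\chi(0))^2/(\gamma\chi(0))$. At small Matsubara frequencies
$$\frac{(1-J\chi(\omega))^2}{\chi(\omega)}=\gamma(\Delta+|\omega|)+O(\omega^2),\tag{9}$$
and hence
$$\chi(\omega)=\frac1J-\sqrt{\frac{\gamma}{J^3}}\sqrt{\Delta+|\omega|}+O(\Delta+|\omega|).\tag{10}$$
Thus $\kappa=\sqrt{J^3/\gamma}$, with no renormalization at any coupling.

**(3) QUANTUM CRITICAL POINT.** The limit $J_0=\lim_{T\to0}J_c(T)$ exists. We have
$$\Delta+T\sqrt\Delta\asymp J_c(T)-J,\tag{11}$$
and, for small $T$,
$$J_c(T)-J_0\asymp T^{3/2}.\tag{12}$$
Every $T\to0$ limit of $C$ along the phase boundary obeys
$$C_\infty(\tau)\sim\sqrt{\frac{\gamma}{8\pi J_0^3}}\;|\tau|^{-3/2},\qquad|\tau|\to\infty.\tag{13}$$

## 3. The single-site problem

### 3.1 Correlation inequalities

Cut the circle into slices of width $a$. For $K\ge0$ the single spin becomes a finite Ising ferromagnet, whose correlators converge as $a\to0$. It has nearest neighbor "time bonds" with $\tanh J_\tau=e^{-2\Gamma a}$, and separate bonds arising from $K$.

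We may therefore use the standard inequalities [11]. In non-negative fields, moments are non-negative and increase with $K$ (Griffiths). Connected two-point functions are non-negative and decrease with such fields, so $m$ is concave for $h\ge0$ (GHS). At $h=0$ the connected four-point function $u_4$ is non-positive (Lebowitz).

We need two further estimates. Both use random currents [12], which have been applied in continuous time in Ref [13].

The first is an inequality of Simon-Lieb type [14], for a connected correlator in a field. If $K\ge K'\ge0$, then
$$G_h[K]\le G[K']+G[K']*(K-K')*G_h[K].\tag{14}$$

To prove it, begin with $h=0$. Regard $\delta=K-K'$ as a set of added bonds, and use primes for the model without them. Take a current $n_1$ on all bonds with sources $x,y$, and a sourceless current $n_2$ on the primed bonds. By the switching lemma for nested graphs [15], $\langle\sigma_x\sigma_y\rangle-\langle\sigma_x\sigma_y\rangle'$ is the normalized weight of those pairs for which $n_1+n_2$ does not join $x$ to $y$ along primed bonds.

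For such a pair, $n_1$ is odd on some added bond $zw$ with $z$ in the primed cluster of $x$. Making it even extracts a factor $\tanh\delta_{zw}$ and adds the sources $z,w$. As $x$ is joined to $z$, switching moves the sources $x,z$ to $n_2$. Therefore
$$\langle\sigma_x\sigma_y\rangle\le\langle\sigma_x\sigma_y\rangle'+\sum_{z,w}\langle\sigma_x\sigma_z\rangle'\tanh\delta_{zw}\,\langle\sigma_w\sigma_y\rangle.\tag{15}$$

Now represent $h>0$ by a ghost site. The connected correlator is the average of the zero-field correlator on the complement of $S$, where $S$ is the cluster of the ghost in two sourceless currents [12]. Apply (15) on this complement, bound the primed factors by their values on the whole graph, and average over $S$. This gives (14). The case $h<0$ follows by symmetry.

We can also apply (15) to all the bonds leaving an interval $I\ni x$. If $G_I$ is the correlator of the isolated interval, extended by zero, we get
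$$0\le G(x,y)-G_I(x,y)\le\sum_{z\in\partial I}G_I(x,z)G(z,y)+\int_I dz\int_{I^c}dw\,G_I(x,z)K(z-w)G(w,y).\tag{16}$$

The second estimate concerns the response to a change of kernel,
$$\delta G=G*\delta K*G-{\cal D}\,\delta K,\qquad({\cal D}f)(\tau)=\frac12\iint f(z-w)\,|u_4(0,\tau,z,w)|\,dz\,dw.\tag{17}$$
We claim that
$$2G(x,y)G(z,w)e^{-4\Gamma|x-z|}\le|u_4(x,y,z,w)|\le2(8\Gamma+T)\int dv\,G(x,v)G(y,v)G(z,v)G(w,v).\tag{18}$$

Recall [12] that $|u_4|=2G(x,y)G(z,w)\Pr(x\leftrightarrow z)$, for the sum of two independent currents with sources $x,y$ and $z,w$. Given their parities, the time bonds are independent, and each is empty with probability at most $\cosh^{-2}J_\tau=1-e^{-4\Gamma a}$. Occupying all those between $x$ and $z$ gives the lower bound.

For the upper bound, add an independent sourceless current to each of the two currents. Then $\Pr(x\leftrightarrow z)$ is at most the probability that the two resulting clusters, of $x$ and of $z$, meet. A site $v$ lies in the first with probability $G(x,v)G(v,y)/G(x,y)$, and similarly for the second [12].

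Unless both clusters fill the circle, they share a site whose left time bond is empty in one of them. Requiring this costs a factor of at most $4\Gamma a$, because filling the bond cannot remove the site from its cluster. The sum over $v$ gives the term $8\Gamma$. The remaining case is bounded by the average over $v$, which gives the term $T$.

In particular, for $T\le1$ and $f\ge0$,
$$0\le{\cal D}f\lesssim(G*G)\int f\,(G*G),\qquad{\cal D}1\gtrsim\hat G(0)\,G.\tag{19}$$

### 3.2 Self-consistent solution

Iteration of (6) from $C=0$ increases to the smallest non-negative solution, which is strictly positive. It is non-decreasing and left-continuous in $J$. Define $J_c$ as the largest $J$ with $J\chi(0)\le1$. The following comparison principle will be used repeatedly.

*Let $J\le J_c$. Suppose that $P\ge0$ is even and bounded, that $J\hat P(0)\le1$, and that $P$ is a limit of averages over $h$ of $G_h[\gamma k+J^2P]$. Then $P\le C$.*

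Indeed, use (14) with $K'=\gamma k+J^2\min(P,C)$, for which $G[K']\le C$. The function $\delta=\max(P-C,0)$ then obeys
$$\delta\le J^2\,C*\delta*P.\tag{20}$$
Integration shows that $\delta=0$ unless $J\chi(0)=J\hat P(0)=1$. In that case (20) is an equality. A non-zero $\delta$ would then be positive everywhere, contradicting $\hat P(0)=\chi(0)$.

By (17), and the Griffiths and Lebowitz inequalities, the linearization of (6) preserves positivity and has norm at most $J^2\chi(0)^2$. When $J\chi(0)<1$, the implicit function theorem continues the solution smoothly in $J$ and $\gamma$, and the comparison principle identifies the continuation with $C$. Hence (7) holds at $J_c$.

Integrating (14) shows that the successive iterates obey $\chi_{n+1}\le\chi_0+J^2\chi_0\chi_n\chi_{n+1}$ at zero frequency. So $J_c\ge1/(2\chi_0)$. Also $C\ge G[0]$ gives $J_c\le\Gamma\coth\beta\Gamma$. The sufficient condition for $\chi_0<\infty$ quoted in Section 2 follows from (14) with $K'=0$.

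Finally, let $\theta$ be a reflection of the circle. We call $f(\tau,\theta\tau')$, with $\tau,\tau'$ in one half, the *cross block* of a kernel $f$. A kernel with positive semidefinite cross block defines a reflection positive measure [16], so every iterate of (6) has this property. Therefore $C((s+t)/2)^2\le C(s)C(t)$ on $[0,\beta]$. Being log-convex and symmetric about $\beta/2$, $C$ is non-increasing on $[0,\beta/2]$.

## 4. Order parameter and phase boundary

This section proves result (1), with $\gamma>0$ until Section 4.5. The cross block $B$ of $k$ is a positive superposition of $e^{-\Omega(\tau+\tau')}$ and $e^{-\Omega(\beta-\tau-\tau')}$, and so is positive and injective. Apart from continuity and translation invariance, this is the only property of $k$ that we use.

### 4.1 Order parameter

The matrix ${\bf J}=(J_{ij})$ has norm at most $3J$ with probability tending to one. The Gibbs measure then has density at most $e^{O(N)}$ with respect to $\mu_0^{\otimes N}$. A Poisson bound gives, for each $\epsilon$, a length $\ell$ such that with high probability no interval of length $\ell$ contains $\epsilon N$ flips.

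The array $(Q^{ab})$ is therefore tight in $L^2$, and its limits lie in a compact set of continuous kernels. We work along any subsequence on which it converges in law under $\overline{\langle\cdot\rangle}$.

Fix $\theta$ and a finite number of replicas. Collect the paths $B^{1/2}\sigma_i^a$ on the two halves into vectors $w^+$ and $w^-$, the latter reflected. Given the spins at the fixed points of $\theta$, the halves have identical weights, coupled only by $\exp[\gamma(w^+,w^-)]$.

Replace $w^-$ by $Ow^-$, where $O$ is orthogonal and acts on the time and replica indices. Expand the exponential. Each term takes the form $(M,O^{\otimes n}M)$, with $M$ a moment of one half, and this is at most $(M,M)$. Consequently
$$\big\langle\exp\big(\gamma N\,{\rm tr}[(O-1){\cal M}]\big)\big\rangle\le1,\qquad{\cal M}^{ab}=B^{1/2}\,Q^{ab}(\cdot,\theta\,\cdot)\,B^{1/2}.\tag{21}$$
In the limit, therefore, ${\rm tr}[(O-1){\cal M}]\le0$ almost surely whenever $O-1$ has finite rank. Reflections $O$ show that the quadratic form of $\cal M$ is non-negative, and small rotations show that $\cal M$ is symmetric. Since $B^{1/2}$ has dense range, the cross block of $(Q^{ab})$ is symmetric and positive semidefinite. By continuity this holds for all $\theta$ at once.

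Symmetry means that $Q^{ab}(x,y)=Q^{ab}(\theta x,\theta y)$ whenever $\theta$ separates $x$ from $y$. Two nearby reflections compose to a small translation, so $Q^{ab}$ is an even function of $x-y$. For $a\ne b$ we may translate one replica alone without changing the law. All translates of $Q^{ab}$ are then even, so it is a constant $q^{ab}$. Writing $y^a=Q^{aa}$, positivity gives
$$y^1(\tau)+y^2(\tau)-2q^{12}\ge0.\tag{22}$$

The Dovbysh-Sudakov theorem [17] applies to the exchangeable Gram array $Q^{ab}(0,0)$. It gives $q^{ab}=v^a\cdot v^b$ for $a\neq b$, where the $v^a$ lie in the unit ball of a Hilbert space, and the pairs $(y^a,v^a)$ are independent and identically distributed given a random measure. (The labels $y^a$ are included by encoding each as a number added to the diagonal.)

Let ${\cal S}_2$ be the support of $(y^1,y^2,q^{12})$. Almost surely each pair $(y^a,v^a)$ is a limit point of the others, so $(y^a,y^a,|v^a|^2)\in{\cal S}_2$. In particular $y^a-|v^a|^2$ is a positive semidefinite kernel.

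Now fix any $y$ in the support of $y^1$. Let $q$ be the largest number with $(y,y,q)\in{\cal S}_2$, and put $P=y-q$. Then $q\ge0$, and $P\ge0$ by (22).

Let $\phi\ge0$ be a continuous function of $Q^{11},Q^{22},Q^{12}$ which is positive exactly within distance $\epsilon$ of $(y,y,q)$. Its limiting mean is positive. On its support, compactness and the maximality of $q$ give $|v^a|^2\le q+o(1)$ for $a=1,2$ as $\epsilon\to0$. As $v^1\cdot v^2\to q$, we get $|v^1-v^2|\to0$. Thus $\phi$ selects two replicas in the same state, and $P$ is the connected correlator of that state.

### 4.2 Cavity equation

Let $\langle\cdot\rangle_-$ be the Gibbs average without spin $N$. The field on that spin is $h^a=\sum_{j<N}J_{Nj}\sigma_j^a$, which is Gaussian with covariance $J^2Q^{ab}+O(1/N)$. With $\mu$ the normalized law of a damped spin, put $W_a=\int d\mu\,e^{(\sigma,h^a)}$ and $\Xi=\langle W_1\rangle_-$.

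Both are at least 1, and have bounded moments. The mean of $W_1W_2/\Xi^2$ over the $J_{Nj}$ is thus bounded above and below. So the systems with $N$ and $N-1$ spins have the same ${\cal S}_2$, and Section 4.1 applies to both, along a further subsequence. Symmetry between sites gives
$$\overline{\langle\phi\,(Q^{11}+Q^{22}-Q^{12}-Q^{21})\rangle}=\overline{\Xi^{-2}\Big\langle\phi\iint d\mu\,d\mu\;e^{(\sigma^1,h^1)+(\sigma^2,h^2)}(\sigma^1-\sigma^2)^{\otimes2}\Big\rangle_-}+o(1).\tag{23}$$

We can replace $\Xi$ by an average over $n$ further replicas, with an error $O(n^{-1/2})$ uniformly in $N$. The right side then depends continuously on finitely many overlaps. We take $N\to\infty$, and then $n\to\infty$.

In this limit $h^a=J\xi\cdot v^a+\zeta^a(\tau)$. Here $\xi$ is a standard Gaussian vector, and the $\zeta^a$ are independent with covariance $J^2(y^a-|v^a|^2)$. The limit of $\Xi$ does not depend on $\zeta^1$ or $\zeta^2$. Averaging over these two fields gives replica $a$ the kernel $\gamma k+J^2(y^a-|v^a|^2)$ and the static field $J\xi\cdot v^a$.

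Divide (23) by $2\overline{\langle\phi\rangle}$ and let $\epsilon\to0$. Both kernels tend to $\gamma k+J^2P$. The difference of the static fields vanishes in mean square, and hence so does the difference of the magnetizations. We conclude that
$$P\ \text{ is a limit of averages over }h\text{ of }\ G_h[\gamma k+J^2P].\tag{24}$$
If $q=0$ the static fields vanish, and $P$ solves (6).

### 4.3 Stability

We next obtain a form of Plefka's stability condition [18] from the spectrum of $\bf J$. Put $d_i=T^{1/2}\int(\sigma_i^1-\sigma_i^2)\,d\tau$. Let $a_l$ be the limit of $\overline{\langle\phi\;d\cdot{\bf J}^ld\rangle}/(N\overline{\langle\phi\rangle})$, along subsequences, as $N\to\infty$ and then $\epsilon\to0$. We have $a_0=2\hat P(0)$. As the norm of $\bf J$ tends to $2J$, we also have $|a_l|\le4\beta(2J)^l$.

In $a_{l+1}$, integrate by parts in the first factor of $\bf J$. Derivatives of ${\bf J}^l$ give $J^2\sum_{n<l}t_na_{l-1-n}$, where the $t_n$ are the moments of the semicircle law. Derivatives of the Gibbs weights insert
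$$J^2\sum_{b=1}^3c_b\Big(\frac1N\sum_id_i\sigma_i^b,\ \frac1N\sum_j({\bf J}^ld)_j\,\sigma_j^b\Big),\qquad(c_1,c_2,c_3)=(1,1,-2).$$
The first entry tends to the constant function $\pm T^{1/2}\hat P(0)$ for $b=1,2$. It tends to zero for $b=3$, because $v^1-v^2\to0$. Therefore
$$a_{l+1}=J^2\sum_{n<l}t_na_{l-1-n}+J^2\hat P(0)\,a_l.\tag{25}$$

The series $a(z)=\sum a_lz^{-l-1}$ and $t(z)=\sum t_lz^{-l-1}$ converge for $z>2J$, where
$$[z-J^2t(z)-J^2\hat P(0)]\,a(z)=2\hat P(0).$$
If $\hat P(0)>0$ the bracket cannot vanish, so it is positive for all $z>2J$. Since $t(2J)=1/J$, we obtain
$$J\hat P(0)\le1.\tag{26}$$

Half of result (1) now follows. Suppose that $q_N\to0$ along a subsequence. Then $q=0$, so $P$ is a non-negative solution of (6) obeying (26). Hence $C\le P$ and $J\le J_c$.

### 4.4 Free energy

From now on $J\le J_c$. By (24), (26) and the comparison principle, every $y$ in the support lies in
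$${\cal Y}=\{q_1+P:\ 0\le q_1\le1,\ P\text{ even},\ 0\le P\le C\}.$$
This set is convex and weakly compact. We must still exclude $q>0$, and we do so by comparing free energies.

*Upper bound.* Consider
$$\frac1N\ln\big\langle\exp(-\tfrac14NJ^2\|Q^{11}-y\|^2)\big\rangle.\tag{27}$$
This is non-positive, and has variance $O(1/N)$ by Gaussian concentration [17]. As $y$ is in the support, it exceeds any fixed negative number with probability bounded below. Its mean therefore tends to zero, and we may insert the exponential in ${\cal Z}_N$ without changing the limiting pressure.

Now use Guerra's interpolation [19]. For $q\ge0$, and independent Gaussian $h_i$ of variance $J^2q$, replace $X-\frac14NJ^2\|Q^{11}\|^2$ by
$$\sqrt t\,X+\sqrt{1-t}\sum_ih_i\int\sigma_i-NJ^2\big[\tfrac t4\|Q^{11}\|^2+\tfrac{1-t}2(q,Q^{11})\big].$$
The $t$ derivative of the pressure is $\frac14J^2\overline{\langle\beta^2q^2-\|Q^{12}-q\|^2\rangle}$. Hence, along our subsequence,
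$$\limsup p_N\le\Phi(y,q)\equiv\overline{\ln Z_h[\gamma k+J^2(y-q)]}+\tfrac14J^2(\beta^2q^2-\|y\|^2).\tag{28}$$

We have $\partial_q\Phi=\frac12\beta^2J^2q(1-\lambda)$, where $\lambda=\overline{m^2}/q$. For $0<q\le\inf y$, the ratio $\lambda$ is strictly decreasing in $q$, as in the Latała-Guerra lemma [19]. This is because the kernel decreases with $q$, while $m(h)/h$ decreases strictly with $|h|$ by GHS and analyticity.

For $y=q_1+P\in{\cal Y}$ with $q_1>0$, we have $\lambda<J^2\chi(0)^2\le1$ at $q=q_1$. So $\Phi(y,\cdot)$ has a unique minimizer $q(y)$ on $[0,\inf y]$, and
$$\text{either }q(y)<q_1\quad\text{or}\quad q(y)=q_1=0.\tag{29}$$
It satisfies $\lambda=1$ if $q(y)>0$, and $\lambda(0^+)\le1$ if $q(y)=0$. Single-site averages are weakly continuous in the kernel, so $q(y)$ is weakly continuous. Thus $\Psi(y)=\Phi(y,q(y))$ is weakly upper semicontinuous, and attains its maximum on $\cal Y$.

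We claim that $C$ is the only maximizer. Let $y=q_1+P$ be one, and let $y'$ be the full single-site correlator $\overline{\langle\sigma(\tau)\sigma(0)\rangle}$ at $(y,q(y))$. The constant $q_1-q(y)\ge0$ in the kernel can be decoupled by a further static Gaussian field. So $y'$ is a mixture of functions $m^2+G_h[\gamma k+J^2P]$, and lies in $\cal Y$.

Put $y_t=y+t(y'-y)$. For small $t$ we have $q(y_t)\le\inf y$. In the first case of (29) this follows by continuity. In the second case $y_t\le C$, so $q(y_t)=0$. Therefore
$$\Psi(y_t)-\Psi(y)\ge\Phi(y_t,q(y_t))-\Phi(y,q(y_t))=\tfrac12tJ^2\|y'-y\|^2+o(t),$$
and we must have $y'=y$.

As $\overline{m^2}=q(y)$, the function $P'=y-q(y)$ is then the average of $G_h[\gamma k+J^2P']$. It also obeys (26). For $q(y)=0$ this is the condition $\lambda(0^+)\le1$. For $q=q(y)>0$, integration by parts and the Schwarz inequality give $J^2q\hat P'(0)=\overline{hm}\le Jq$.

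The comparison principle gives $P'\le C$. We may thus take $q_1=q(y)$ in (29), which forces $q(y)=0$. Then $y$ solves (6) and $y\le C$, so $y=C$. Note that $\Psi(C)=p_*$.

*Lower bound.* We use a restricted second moment, as in Refs [9,19]. Let $J<J_c$, and let $\mu_*$ be the single-site law with kernel $\gamma k+J^2C$. Let $\Pi$ project on $n$ real Fourier modes, chosen so that ${\rm tr}(1-\Pi)C\le\epsilon$. Let $A$ be the event that $\|Q^{11}-C\|\le\epsilon$ and ${\rm tr}(1-\Pi)Q^{11}\le2\epsilon$. Completing the square gives
$${\cal Z}_N\ge e^{Np_*}Y,\qquad Y=\int_Ad\mu_*^{\otimes N}\exp\big(X-\tfrac14NJ^2\|Q^{11}\|^2\big).$$
Here $\overline Y\to1$, and $\overline{Y^2}$ is the integral of $\exp(NJ^2\|Q^{12}\|^2/2)$ over $A\times A$. On that set $\|Q^{12}\|^2\le\|\Pi Q^{12}\Pi\|^2+4\epsilon\beta$.

Linearize the first term with an $n\times n$ Gaussian matrix $M$ whose entries have variance $J^2$. The Griffiths and GHS inequalities give $\mu_*(e^{(f,\sigma)})\le\mu_*(e^{(|f|,\sigma)})\le e^{\chi(0)\|f\|^2/2}$. For $\sigma^2\in A$, the integral over $\sigma^1$ is therefore at most $\exp[\chi(0)(\chi(0)+\epsilon)\|M\|^2/2]$. For small $\epsilon$ we get
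$$\overline{Y^2}\le e^{2J^2\beta\epsilon N}\big[1-J^2\chi(0)(\chi(0)+\epsilon)\big]^{-n^2/2}.\tag{30}$$

By the Paley-Zygmund inequality, $Y\ge1/4$ with probability at least $e^{-O(\epsilon N)}$. Concentration of $\ln{\cal Z}_N$ then gives $\liminf p_N\ge p_*-O(\sqrt\epsilon)$. So $\liminf p_N\ge p_*$, and this extends to $J_c$ by continuity.

The two bounds prove (8). They also show that the support contains only $C$, so $Q^{11}\to C$. Finally, $p_N$ is convex in $J$, and
$$\frac{dp_N}{dJ}=\frac J2\overline{\langle\|Q^{11}\|^2-\|Q^{12}\|^2\rangle},\qquad\frac{dp_*}{dJ}=\frac J2\|C\|^2,\tag{31}$$
where the second derivative is taken from the left. Convexity gives $\liminf dp_N/dJ\ge dp_*/dJ$, and hence $q_N\to0$.

### 4.5 Insulating spins

For $\gamma=0$, (21) carries no information. We show instead that the support $\cal S$ of $Q^{11}$ contains one well behaved point of largest norm.

Given a symmetric kernel $f$ and a reflection, let $\sum s_l\,u_l\otimes u_l'$ be the singular value decomposition of the cross block. Let $f^+$ be the reflection symmetric kernel which agrees with $f$ on the first half and has cross block $\sum s_l\,u_l\otimes u_l$. Define $f^-$ likewise from the second half and the $u'_l$. Then $\|f^+\|^2+\|f^-\|^2=2\|f\|^2$.

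The reflection Schwarz inequality [16] bounds $\overline{\langle e^{t(f,Q^{11})}\rangle}$ by the geometric mean of the same quantities for $f^\pm$. Taking $N\to\infty$ and then $t\to\infty$, we find
$$2\max_{z\in{\cal S}}(f,z)\le\max_{z\in{\cal S}}(f^+,z)+\max_{z\in{\cal S}}(f^-,z).$$
If $f=y$ is a point of $\cal S$ of largest norm, this forces $y^\pm$ to be such points too.

Among these points, choose $y$ to maximize $(k,y)$. Since
$$(k,y^++y^--2y)=2\sum_l s_l\big(u_l-u_l',B(u_l-u'_l)\big),$$
we must have $u_l=u_l'$. Every cross block of $y$ is thus symmetric and positive semidefinite. As in Section 4.1, $y$ is translation invariant and non-negative.

If $q_N\to0$ along a subsequence, then $Q^{ab}=0$ for $a\ne b$ in the limit. Sections 4.2 and 4.3 apply at this $y$ with $q=0$, and give $J\le J_c$.

Conversely, let $J<J_c$, and add a weak bath with kernel $k'=y+\epsilon k$. For small $\gamma$, (8) holds with this bath. It then holds at $\gamma=0$, since $p_N$ is uniformly Lipschitz in $\gamma$.

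The argument used for (27) gives $p_N(\gamma)\ge p_N(0)+\gamma(k',y)/2-o(1)$. On the other hand $\partial_\gamma p_*=(k',C)/2$. So $(k',y)\le(k',C)$, and $\epsilon\to0$ gives $\|y\|\le\|C\|$. As $y$ has the largest norm in $\cal S$, (31) implies $q_N\to0$. This completes result (1).

For $\gamma=0$, the bounds of Section 3.2 (applied at the given temperature) place the transition between $\Gamma=J\tanh\beta\Gamma$ and $\Gamma=2J\tanh\beta\Gamma$. Even this crude consequence halves the threshold of Ref [10].

## 5. Scaling near the quantum critical point

We now analyze (6) under the conditions of results (2) and (3). Both $J$ and $\chi(0)$ are bounded above and below. We write $K=\gamma k+J^2C$ and $\rho(\tau)=(1+|\tau|)^{-3/2}$, with $|\tau|\le\beta/2$ on the circle.

### 5.1 Frequency dependence

We show that the self-energy has no term of order $|\omega|$, so that the damping is not renormalized. This is a uniform version of the Shiba relation for a single impurity [20]. The method is to switch on $K$ in order of increasing range.

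Let $K_L=K\,1_{|\tau|\le L}$, so that $G[K_L]\le C$. Write $g_\omega$ for the transform of $G[K_L]$, and $D_\omega$ for that of ${\cal D}\,\partial_LK_L$. Put
$$\nu_L=\hat K_L(0)-\hat K_L(\omega),\qquad R=g_0-g_\omega-g_0g_\omega\nu_L.$$
From (17),
$$\partial_LR=2K(L)(g_0+g_\omega\cos\omega L)R-(D_0-D_\omega)+\nu_L(g_\omega D_0+g_0D_\omega).\tag{32}$$

Let $b(L)=K(L)(C*C)(L)$. By (19), $|D_\omega|\le D_0\lesssim b(L)$. Since $1-\cos\omega\tau\ge0$, (19) also gives
$$0\le D_0-D_\omega\lesssim b(L)(g_0^2-g_\omega^2)\lesssim b(L)(|R|+\nu_L).$$
At $L=0$ the spin is free and $R=O(\omega^2)$. As $b\lesssim K$ and $\int K\lesssim1$, Gronwall's inequality yields
$$|R|\lesssim\omega^2+\int_0^{\beta/2}b(L)\,\nu_L\,dL.\tag{33}$$
At $L=\beta/2$, with $\eta=\chi(0)-\chi(\omega)$, the definition of $R$ reads
$$\eta\,[1-J^2\chi(0)\chi(\omega)]=\gamma\chi(0)\chi(\omega)[\hat k(0)-\hat k(\omega)]+R.\tag{34}$$

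We use these relations twice. First, monotonicity of $C$ gives $(C*C)(L)\le2\chi(0)C(L/2)\lesssim1/L$, while $\nu_L\lesssim|\omega|L$. So $|R|\lesssim|\omega|$ for $|\omega|\le1$. The left side of (34) is at least $J^2\chi(0)\eta^2$, and so $\eta\lesssim\sqrt{|\omega|}$.

For $0<\tau\le\beta/2$, choose a Matsubara frequency in $[\pi/\tau,2\pi/\tau]$. Monotonicity gives $\eta\ge2\tau C(\tau)$. Hence
$$C,\quad K,\quad C*C\ \lesssim\ \rho.\tag{35}$$

Now $b(L)\lesssim(1+L)^{-3}$ and $\nu_L\lesssim\omega^2(1+L)^{3/2}$, so (33) improves to $R=O(\omega^2)$. Dividing (34) by $\chi(0)\chi(\omega)$ gives (9), and (10) follows because $J\chi(\omega)\le1$.

We shall also need
$$1-J^2\chi(\omega)^2\gtrsim\min(1,\sqrt{|\omega|}).\tag{36}$$
This follows from (9) at small $\omega$, and from $C\ge G[0]$ otherwise.

### 5.2 Approach to the phase boundary

Let $J<J_c$, and define ${\cal T}f=J^2(C*f*C-{\cal D}f)$ on even functions. This operator is symmetric, preserves positivity, and has norm less than 1. Differentiating (6) gives $\partial_JK=(1-{\cal T})^{-1}2JC$.

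Let $w\ge0$ be $(1-{\cal T})^{-1}1$, normalized to have mean 1. Put $A=\int wC$ and $U=\int w\,{\cal D}1$. Using ${\cal T}1=J^2\chi(0)^2-J^2{\cal D}1$ to find the normalization, we obtain the exact relation
$$\frac{d}{dJ}\big(J^2\chi(0)\big)=\frac{2JA}{1-J^2\chi(0)^2+J^2TU}.\tag{37}$$

We claim that $A\asymp U\asymp1$. The Schwarz inequality gives $\int(1-{\cal T})^{-1}1\cdot\int(1-{\cal T})1\ge\beta^2$, which is the statement $U\le\int{\cal D}1$. With (19) and (35), this shows that $A\lesssim U\lesssim1$.

It remains to bound $A$ from below. Let $V=\int w\rho$ and $f=J^2{\cal D}w$, so that $0\le f\lesssim V\rho$. For $\omega\ne0$ we have $\hat w=-\hat f/(1-J^2\chi(\omega)^2)$. Therefore
$$\sup|w-1|\le2\sup f+\hat f(0)\,T\sum_{\omega\ne0}\frac{J^2\chi(\omega)^2}{1-J^2\chi(\omega)^2}\lesssim V,$$
where we used (36) and $T\sum\chi(\omega)^2=\int C^2\lesssim1$.

On $|\tau|\le\ell$, $C\ge G[0]$ is bounded below, while the integral of $\rho$ outside is $O(\ell^{-1/2})$. So $V\le c_\ell A+O(\ell^{-1/2})(1+V)$, with $c_\ell$ independent of $T$ and $J$. But also $\chi(0)-A=\int(1-w)C\lesssim V$. Taking $\ell$ large and fixed gives $A\gtrsim1$.

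Put $x=1-J\chi(0)$. As $\chi(0)$ increases with $J$, the left side of (37) lies between $-J\,dx/dJ$ and $-2J\,dx/dJ$. Hence $-(x+T)\,dx/dJ\asymp1$. Integrating from $J_c$ gives $x^2+Tx\asymp J_c-J$. Since $\Delta\asymp x^2$, this is (11).

### 5.3 Temperature dependence

Choose a sequence $T\to0$ along which $J_c(T)$ converges, to $J_0$ say, and the monotone functions $C$ at $J_c(T)$ converge pointwise to $C_\infty$. By (16) and (35), these correlators are approximated uniformly in $T$ by those of long isolated intervals. So $C_\infty$ is the correlator on the infinite line with kernel $K_\infty=\gamma k_\infty+J_0^2C_\infty$, where $k_\infty$ is (3) at $T=0$.

Dominated convergence gives $J_0\hat C_\infty(0)=1$, and (10) with $\Delta=0$. By a standard Tauberian theorem [21], a monotone even $f\ge0$ with $\hat f(0)-\hat f(\omega)\sim\alpha\sqrt{|\omega|}$ obeys $f\sim\alpha|\tau|^{-3/2}/\sqrt{8\pi}$. This gives (13), and $C_\infty\asymp\rho$.

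Now take any small $T$, and use the method of images. Write $f^p(\tau)=\sum_nf(\tau+n\beta)$. This operation commutes with convolution, and $k=k_\infty^p$. The images add a term of order $T^{3/2}$ to the kernel. We claim that their effect on the circle is
$$G[K_\infty^p]=C_\infty^p-E,\qquad E\asymp T^{3/2}C_\infty^p.\tag{38}$$

Let $L=\beta^{7/8}$, $\delta=K_\infty1_{|\tau|>L}$, and $K_s=K_\infty-(1-s)\delta$ for $0\le s\le1$. Let $F_s$ be the sum of images of the line correlator with kernel $K_s$. Let $H_s=G[K_s^p]$ be the correlator on the circle, and put $E_s=F_s-H_s$. We use the norm $\sup|f|/\rho$, in which convolution and summation over images are bounded.

At $s=0$ the kernel has range $L$. Apply (16) with $I=[-2L,2L]$. The total weight multiplying $G(\cdot,y)$ on its right side is $O(L^{-1/2})$. Iteration shows that both correlators are at most $e^{-\lfloor|\tau|/3L\rfloor}$. Applying (16) again with $I=[-\beta/4,\beta/4]$, we see that $E_0$ is smaller than any power of $T$.

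Equations (17) and (19) hold on the line, by the same limit that defined $C_\infty$. The $\cal D$ term there is $O(\rho\int\delta\rho)=O(L^{-2}\rho)$. Therefore
$$\partial_sE_s=(F_s+H_s)*\delta^p*E_s+{\cal D}\delta^p+O(T^{7/4}\rho),\tag{39}$$
where $\cal D$ now refers to the circle.

We have $\delta^p-\delta\asymp T^{3/2}$ on the circle. As long as the norm of $E_s$ is at most 1, $H_s\lesssim\rho$, and (19) gives
$$T^{3/2}H_s\lesssim{\cal D}\delta^p\lesssim T^{3/2}\rho.$$
Gronwall's inequality then shows that $|E_s|\lesssim T^{3/2}\rho$ for all $s$.

Next, $|\partial_sF_s|\lesssim\rho$ and $F_1\asymp\rho$, so $H_s\gtrsim\rho$ on a fixed interval of $s$ near 1. The linear term in (39) preserves positivity. Integrating the source therefore gives $E_1\gtrsim T^{3/2}\rho$, which proves (38).

Both halves of (12) now follow. Let $E\ge c\,T^{3/2}C_\infty^p$, and take $J$ with $1\le J^2/J_0^2\le(1-cT^{3/2})^{-1}$. The function $C'=(J_0/J)^2C_\infty^p$ satisfies $G[\gamma k+J^2C']\le C'$. The iteration of (6) stays below it, so $J\chi(0)\le J_0/J\le1$. Hence $J_c(T)-J_0\gtrsim T^{3/2}$.

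For the other half, take $J=J_0$, where we have just seen that $C\le C_\infty^p$. Apply (14) to the kernels $K_\infty^p$ and $\gamma k+J_0^2C$, and integrate. With $x=1-J_0\chi(0)$, this gives
$$1-J_0\hat E(0)\le(1-x)+x(1-x).$$
Thus $\Delta\asymp x^2\lesssim T^{3/2}$, and (11) gives $J_c(T)-J_0\lesssim T^{3/2}$. In particular $J_0$ does not depend on the sequence chosen. This completes result (3).

With $r=J_0-J$, we obtain three regimes at small $T$.

(I) *Fermi liquid, $r\gg T^{3/2}$.* Here $\Delta\asymp r$.

(II) *Quantum critical, $|r|\ll T^{3/2}$.* Here $\Delta\asymp T^{3/2}$.

(III) *Spin glass side, $r<0$.* There is glass order for $T\ll|r|^{2/3}$, and none for $T\gg|r|^{2/3}$. In the classical strip $0\le J_c(T)-J\lesssim T^2$, we have $\Delta\asymp(J_c(T)-J)^2/T^2$.

## 6. Conclusions

The infinite range Ising model, damped or not, orders exactly where its self-consistent local susceptibility reaches $1/J$. With damping, the main crossovers of Ref [3] hold beyond the Landau expansion, and the amplitude of the square root singularity is known exactly. Several questions are not settled here:

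- Equations (11) and (12) hold only up to constant factors. The precise crossover function of Ref [3] would require, among other things, the limits of $A$ and $U$ in (37).
- Our estimates apply at Matsubara frequencies. Pointwise control of the real frequency spectrum needs further work.
- We have proved order for $J>J_c$, but have not described the replica symmetry breaking or the dynamics of the glass.
- The correlation inequalities are specific to Ising spins, and the electrons enter only as an Ohmic bath. Vector spins will need a substitute for (14).
- In finite dimensions, rare regions are expected to alter or smear the transition [22]. Our results do not test the scaling hypotheses of Ref [3] for that case.
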